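\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\osc}{\operatorname{osc}}

\title{Logarithmic height correlations in the planar Abelian sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the stationary Abelian sandpile on $\ZZ^2$ and two sites at distance $r$. For $i,j\ge2$, we prove that the covariance of the events that the sites have heights $i$ and $j$ is an explicit constant times $r^{-4}\log^2r$, up to an error $O(r^{-4}\log r)$. This confirms the prediction of Jeng, Piroux and Ruelle from logarithmic conformal field theory, including the constants. Earlier lattice computations required one of the heights to equal $1$. We count arcs in a spanning tree by means of a unipotent connection, following the treatment of double dimer arcs by Lis, Rey and Ryan, and combine the resulting formula with arm estimates.
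\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation}
In the stationary state $\nu$ of the Abelian sandpile on $\ZZ^2$, every site $x$ has a height $h_x\in\{1,2,3,4\}$. We are interested in
\[
\sigma_{ij}(x,y)=\nu(h_x=i,h_y=j)-\nu(h_x=i)\,\nu(h_y=j)
\]
when the Euclidean distance $r$ between $x$ and $y$ is large. Height one corresponds to a local event for the uniform spanning tree. Majumdar and Dhar~\cite{MD} used this to show that $\sigma_{11}\sim-P_1^2/(2r^4)$, where $P_1=\nu(h_x=1)=2(\pi-2)/\pi^3$.

The other heights depend on long branches of the tree. Piroux and Ruelle~\cite{PR} and Jeng, Piroux and Ruelle~\cite{JPR} proposed that they are described by a logarithmic partner of the height one field, in a conformal field theory of central charge $-2$. This predicts that
\begin{equation}\label{eq:conj}
\sigma_{ij}\sim-\frac{P_1^2}{2}\,\alpha_i\alpha_j\,\frac{\log^2r}{r^4}\quad(i,j\ge2),\qquad
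\alpha_2=1,\quad\alpha_3=\frac{8-\pi}{2(\pi-2)},\quad\alpha_4=-\frac{\pi+4}{2(\pi-2)}.
\end{equation}
We refer to the surveys~\cite{Jar,Rue} for this conjecture. To our knowledge it has not been derived on the lattice for any pair $i,j\geq2$.

\subsection*{Discrete models and earlier work}
Take the box $[-N,N]^2\cap\ZZ^2$ and identify all outside vertices to a sink $\partial$. Initially only the sink is burnt, and a vertex may burn when its height exceeds its number of unburnt neighbours. A configuration is \emph{recurrent} if all vertices eventually burn. On any finite graph, with heights between $1$ and the degree, there are as many recurrent configurations as spanning trees~\cite{Dhar}. The measure $\nu$ is the limit as $N\to\infty$ of the uniform measure on recurrent configurations~\cite{AJ}.

Priezzhev~\cite{Pri} expressed the law of one height through the number of neighbours of $x$ that are its descendants in the tree. The closed form of this law was proved in~\cite{PPR,KW}. Poghosyan, Grigorev, Priezzhev and Ruelle~\cite{PGPR} found that $\sigma_{1j}$ is of order $r^{-4}\log r$ for $j\ge2$. Poncelet and Ruelle~\cite{PonR} extended this to several sites, using the line bundle method of Kenyon and Wilson~\cite{KW}. These are the closest results that we know. In both, at most one height exceeds one, so that the other sites only modify the graph locally.

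\subsection*{Main results}
We prove~\eqref{eq:conj}, with an error term.

\begin{theorem}\label{thm:main}
For all $i,j\in\{1,2,3,4\}$, uniformly in the direction of $y-x$, as $r\to\infty$,
\[
\sigma_{ij}(x,y)=-\frac{\gamma_i\gamma_j}{2\pi^2}\,\frac{\log^2r}{r^4}+O\Big(\frac{\log r}{r^4}\Big),
\]
with $\gamma_i$ as in the table below. In particular
\[
\Cov_\nu(h_x,h_y)=-\frac{9}{2\pi^4}\,\frac{\log^2r}{r^4}+O\Big(\frac{\log r}{r^4}\Big).
\]
\end{theorem}

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}
\hline
Height $i$&1&2&3&4\\ \hline\hline
$\pi^2\gamma_i$&$0$&$4-2\pi$&$\pi-8$&$\pi+4$\\ \hline
\end{tabular}
\end{center}
\smallskip

Thus $\gamma_i=-\pi P_1\alpha_i$ for $i\geq2$. We do not determine the coefficient of $r^{-4}\log r$.

The difficulty is that both sites carry a nonlocal condition, namely an \emph{arc} of the tree joining two of their neighbours. Our starting point is the idea of Lis, Rey and Ryan~\cite{LRR}, who build on~\cite{Ken14}. They put vectors at the endpoints of double dimer arcs and a unipotent connection along a zipper, so that closed loops are unaffected while arcs record their crossings of the zipper. We use this device for the arc at $x$, after conditioning on a short oriented arc at $y$.

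The conditioning makes the graph directed, and the formula acquires a defect. We show that the defect is negligible after averaging over the symmetries of the lattice. One logarithm then comes from the zipper, and the other from the sum over the size of the arc at $y$. Configurations in which both arcs are long contribute only $O(r^{-4})$.

\subsection*{Organisation of the article}
\begin{itemize}
\item In Sect.~\ref{sec:formula} we prove the formula for one arc.
\item In Sect.~\ref{sec:trees} we pass from pairs of heights to tree observables.
\item In Sect.~\ref{sec:proof} we prove Theorem~\ref{thm:main}, using a bound on the defect from Sect.~\ref{sec:defect}.
\item In Sect.~\ref{sec:constants} we evaluate the constants.
\item App.~\ref{app:arms} contains the arm estimates, and App.~\ref{app:multi} the expansions around a small pattern.
\end{itemize}

\section{Kenyon's formula for a tree with an arc}\label{sec:formula}

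\subsection{Setup and formula}
We write $B(z,s)$ for the sup-norm ball and $V_z$ for the set consisting of $z$ and its four neighbours. A \emph{symmetry at $z$} is one of the eight lattice symmetries fixing $z$. Constants $c$ may change from line to line, and $N$ is always large in terms of $r$.

Let $\PP$ be the law of the uniform spanning tree of the wired box, oriented towards $\partial$, and let $Z$ be the number of trees. Forests are always spanning and are oriented towards their roots. The \emph{branch} of a vertex is its path to the root.

Let $\Delta$ be the positive Dirichlet Laplacian and $G=\Delta^{-1}$. As $N\to\infty$, differences of $G$ converge to those of $\cG(a,b)=-\mathfrak a(a-b)$. Here $\mathfrak a(z)=\frac1{2\pi}\log|z|+\mathrm{const}+O(|z|^{-2})$ is the potential kernel, with $\mathfrak a(0)=0$. We freely use Harnack's inequality and the \emph{difference estimates}: a harmonic function bounded by $1$ on $B(z,t)$ has $k$-th differences $O(t^{-k})$ on $B(z,t/2)$. See~\cite[Chapters 4 and 6]{LL}.

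Let $C$ be an acyclic set of oriented edges $z\to z^+$ with distinct tails, and let $C^\circ$ be the set of tails. We also write $C$ for the event that the tree contains these oriented edges. Put $\nabla_Cf=(f(z)-f(z^+))_{z\in C^\circ}$. Replacing the rows of $\Delta$ indexed by $C^\circ$ with $\nabla_C$ gives the Laplacian $\Delta^C$ of the directed graph in which these steps are forced. Let $G^C$ be its inverse. The matrix-tree theorem and a Schur complement give, for $b\notin C^\circ$,
\begin{equation}\label{eq:cond}
\PP(C)=\frac{\det\Delta^C}{Z}=\det\nabla_CG,\qquad
G^C(a,b)=G(a,b)-G(a,\cdot)\,(\nabla_CG)^{-1}\,\nabla_CG(\cdot,b).
\end{equation}
Here $\nabla_C$ acts on the first variable, and $\nabla_CG$ is restricted to $C^\circ\times C^\circ$.

We also need the all-minors matrix-tree theorem~\cite{Cha,Fom}. Set $G^C(\cdot,\partial)=1$. For a vertex set $X$, distinct $a_1,\dots,a_k\notin X$ and distinct $z_1,\dots,z_k\notin X$, one of which may be $\partial$,
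\begin{equation}\label{eq:minors}
\det\Delta^C\,\det\big[G^C(a,z)\big]_{a\in(X,a_1,\dots,a_k),\ z\in(X,z_1,\dots,z_k)}=\sum_{\tau\in S_k}\operatorname{sgn}(\tau)\,n_\tau .
\end{equation}
Here $n_\tau$ counts the forests of the directed graph rooted at $X\cup\{z_1,\dots,z_k,\partial\}$ in which each $a_l$ lies in the tree of $z_{\tau(l)}$.

A \emph{pattern at $y$} is a tree $C$ in $\ZZ^2$, oriented towards a leaf $y'$, whose last edge is $e=(y\to y')$. Its vertex set is $V(C)=C^\circ\cup\{y'\}$, and its size $d(C)$ is the least $d$ with $V(C)\subset B(y,d)$. Patterns in which $C^\circ$ separates $y'$ from infinity never occur, and we discard them.

Let $u,v,w$ be distinct neighbours of $x$, and let $\bar v$ be the neighbour opposite to $v$. Let $X=\{x\}$; if $u$ and $w$ are opposite, we also allow $X=\{x,\bar v\}$. The \emph{arc event} $\cA=\cA(u,v,w;X)$ is the event that the branch of $u$ passes through $v$, that $v\to x\to w$, and that $\bar v\to x$ if $\bar v\in X$.

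There is a unique symmetry at $x$ after which $u=x+(1,0)$ and $(u,v,w)$ is counterclockwise. In these coordinates, and with $R=r/4$, the \emph{zipper} is the following dual path. It starts at $x+(\frac12,\frac12)$ and goes straight up to distance $R/2$. It then follows the boundary of $B(x,R/2)$ to the side facing away from $y$, and goes straight to the boundary of the box. Let $\zeta$ be the set of edges $(z,z')$ that it crosses, oriented from its right to its left. For a kernel $\Gamma$ and functions $f,f'$, define
\begin{align*}
\Lambda_\Gamma(f,f')&=\det\big[(\Gamma(a,b))_{b\in X},\ f(a),\ f'(a),\ 1\big]_{a\in(X,u,v,w)},\\
\cI(\Gamma)&=\sum_{(z,z')\in\zeta}\Lambda_\Gamma\big(\Gamma(\cdot,z),\ \Gamma(\cdot,z')-\Gamma(\cdot,z)\big).
\end{align*}

It remains to define the defect. Let $(p,q,o)$ be a cyclic shift of $(u,v,w)$, and let $Q$ be a self-avoiding path from $o$ to $\partial$ avoiding $X$. Let $\Omega$ be the box minus $X\cup Q$. A closed path in $\Omega$ does not wind around $x$. So all paths from $p$ to $y$ in $\Omega$ have the same net number $\ell_p(Q)$ of crossings of the zipper; we set $\ell_p(Q)=0$ if there is no such path.

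Consider the forests rooted at $X\cup\{y,y',\partial\}$ that contain $C\setminus e$ and in which the branch of $o$ is $Q$. Let $n^+(Q,C)$ count those in which $p$ lies in the tree of $y$ and $q$ in that of $y'$. Let $n^-(Q,C)$ count those in which it is the other way round.

\begin{proposition}\label{prop:formula}
We have $\PP(\cA)=\cI(G)$. For every pattern $C$ at $y$ with $d(C)\le r/10$,
\[
\PP(\cA\cap C)=\PP(C)\,\cI(G^C)+\cD(C),\qquad
\cD(C)=\frac1Z\sum_{(p,q,o)}\sum_Q\ell_p(Q)\big(n^+(Q,C)-n^-(Q,C)\big).
\]
\end{proposition}

\begin{remark}
This is the spanning tree counterpart of the formula of~\cite{LRR}. Write the determinant of the Laplacian as a Pfaffian in anticommuting vectors $(\psi_z,\bar\psi_z)$. The connection $\left(\begin{smallmatrix}1&\alpha\\0&1\end{smallmatrix}\right)$ on the zipper adds $\pm\alpha\sum_\zeta\bar\psi_z\bar\psi_{z'}$ to the quadratic form. Closed loops keep their weight $2-\operatorname{tr}=0$, in the sense of~\cite{Ken11}. With boundary vectors at $u,v,w$ and $\partial$, the coefficient of $\alpha$ is $\pm\cI$. Without the conditioning, zipper sums for such events go back to~\cite{Pri,JPR,KW}.
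\end{remark}

\subsection{Proof of the formula}
Apply~\eqref{eq:minors} with sources $u,v,w$ and roots $z,z',\partial$. In each forest counted, add the edge $zz'$. For some cyclic shift $(p,q,o)$, we obtain a forest with one tree for each vertex of $X$, one tree containing a path $Q$ from $o$ to $\partial$, and one tree containing a path $P$ from $p$ to $q$. The sign is $+$ if $P$ crosses from $z$ to $z'$, and $-$ otherwise.

Conversely, fix such a forest containing the edges of $C$. A crossing of the zipper by $P$ contributes exactly when $C$ receives its prescribed orientation after the tree of $P$ is oriented towards that crossing.

Close $P$ through $x$. The resulting cycle has $Q$ on its outside. It therefore encloses the first face of the zipper if and only if $(p,q)=(u,v)$. Hence the net crossing number of $P$ is $\chi=\one\{(p,q)=(u,v)\}$. Without $C$, this proves $\PP(\cA)=\cI(G)$, because adding the edges at $x$ prescribed by $\cA$ is a bijection onto $\cA$.

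If $P$ avoids $C^\circ$, the orientation of $C$ does not depend on the crossing. The forests with the correct orientation, $n^0$ in number, contribute $\chi n^0$.

If $P$ meets $C^\circ$, then it must follow $C$ up to and including $e$, and the admissible crossings are those on the $y'$ side of $e$. When $P$ visits $y$ before $y'$, these crossings sum to $-\ell_q$. Otherwise they sum to $\ell_p$. In both cases $\chi=\ell_p-\ell_q$. The total for given $Q$ is thus
\[
\chi n^0-\ell_qn^++\ell_pn^-=\chi(n^0+n^+)-\ell_p(n^+-n^-).
\]
Summing $\chi(n^0+n^+)$ over $(p,q,o)$ and $Q$ counts the trees in $\cA\cap C$. \qed

\medskip
Because of the column of ones, $\cI(\Gamma)$ involves only differences of $\Gamma$ in its first variable. For a zipper edge at distance $\rho$ from $x$, the difference estimates and odd reflection in the sides of the box give
\begin{equation}\label{eq:columns}
\osc_{V_x}G(\cdot,z)=O(\rho^{-1}),\qquad\osc_{V_x}\big(G(\cdot,z')-G(\cdot,z)\big)=O(\rho^{-2}),
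\end{equation}
uniformly in $N$. By~\eqref{eq:cond}, the same holds for $G^C$, with constants depending on $C$. We may therefore let $N\to\infty$ in Proposition~\ref{prop:formula}, replacing $G$ by $\cG$.

\section{Heights and spanning trees}\label{sec:trees}

\subsection{The observables}
Given a spanning tree, let $w$ be the parent of $x$ and $D$ its set of children. Let $S$ be the set of neighbours of $x$ whose branch contains $x$. Put
\[
U_1=\tfrac14\one\{D=\emptyset\},\qquad
U_2=\tfrac12\one\{D=\{v\}\text{ with }xv\perp xw,\text{ and }2x-w\notin S\},\qquad U_3=|S|,
\]
and define the following functions of $(w,D,S)$:
\begin{equation}\label{eq:H}
\begin{aligned}
H_1&=U_1,&H_3&=\tfrac32-5U_1-2U_2-\tfrac12U_3,\\
H_2&=U_1+U_2,&H_4&=-\tfrac12+3U_1+U_2+\tfrac12U_3.
\end{aligned}
\end{equation}
We write $H_i(x)$ for the resulting random variables.

\begin{lemma}\label{lem:kernel}
Consider a forest with two trees $T_x\ni x$ and $T_\partial\ni\partial$. Let $S$ be the set of neighbours of $x$ in $T_x$, and $D$ the set of those joined to $x$ by an edge of the forest. Then
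\[
\sum_{w\sim x,\ w\in T_\partial}H_i(w,D,S)=\one\{|S|<i\}.
\]
\end{lemma}

\begin{proof}
Summing $1,U_1,U_2,U_3$ over $w$ gives $4-|S|$, $\one\{|S|=0\}$, $\one\{|S|=1\}$ and $|S|(4-|S|)$. Only the third needs comment. If $D=\{v\}$ and both neighbours perpendicular to $v$ lie in $T_\partial$, then so does $\bar v$. Otherwise a cycle through $x$ on the vertices of $T_x$ would separate those two neighbours. It remains to substitute $|S|=0,\dots,4$ in~\eqref{eq:H}.
\end{proof}

Call a pattern at $x$ a \emph{star} if all its edges are incident to $x$. Up to linear combinations of indicators of stars,
\begin{equation}\label{eq:U}
U_1\equiv0,\qquad U_3\equiv\sum_{u,v,w}\one_{\cA(u,v,w;\{x\})},\qquad
U_2\equiv-\frac12\sum_{\substack{u,v,w\\u=2x-w}}\big(\one_{\cA(u,v,w;\{x\})}-\one_{\cA(u,v,w;\{x,\bar v\})}\big).
\end{equation}
So $H_i(x)$ is a constant plus a finite combination of stars and arc events. Denote the coefficient of $\cA$ by $w_i(\cA)$. Each arc event is a disjoint union of patterns, indexed by the path from $u$ to $v$. We thus obtain
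\begin{equation}\label{eq:expansion}
H_i(x)=\mathrm{const}+\sum_Cw_i(C)\one_C,
\end{equation}
where a pattern is listed once for each of the finitely many terms, or \emph{types}, from which it arises. The coefficients are bounded and invariant under the symmetries at $x$.

\subsection{Arm estimates and the two-site identity}
Let $L_x(s)$ be the event that the branch of some neighbour of $x$ leaves $B(x,s)$ and later passes through $x$. Let $\cT(x,s)$ be the event that $V_x$ contains three vertices, no two of which are joined by a path of the forest inside $B(x,s)$. Call a forest with three trees $T_x\ni x$, $T_y\ni y$, $T_\partial\ni\partial$ \emph{exceptional} if $V_x$ and $V_y$ both meet all three trees. The following is proved in App.~\ref{app:arms}.

\begin{proposition}\label{prop:arms}
There are constants $K$ and $\eta>0$ such that the following hold.
\begin{enumerate}
\item[(a)] $\PP(L_x(s))\le cs^{-2}$ in every box containing $B(x,2s)$.
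\item[(b)] $\PP(L_x(s)\cap L_y(s))\le cs^{-4}$ for $s\le r/10$. There are at most $cr^{-4}Z$ exceptional forests.
\item[(c)] Let $\rho\le r/(10K)$, let $a,b\in B(y,\rho)$, and let $p,q,o$ be neighbours of $x$. There are at most $cr^{-2}Z$ forests with three trees containing respectively $\{p,a\}$, $\{q,b\}$ and $\{o,\partial\}$. The path from $o$ to $\partial$ meets $B(y,\rho)$ in at most $cr^{-2}(\rho/r)^{2+\eta}Z$ of them. This last bound gains a factor $k^{-2}$ if we also require $\cT(y,k)$, where $k\le\rho$.
\end{enumerate}
\end{proposition}

By (a) and~\eqref{eq:cond}, expectations of the $H_i$ and of their products converge as $N\to\infty$. From now on $\PP$ and $\EE$ refer to this limit, except when we count forests. Part (a) also gives
\begin{equation}\label{eq:moments}
\sum_{d(C)\le s}|w_i(C)|\,\PP(C)\,d(C)^2=O(\log s),\qquad\sum_{d(C)\le s}|w_i(C)|\,\PP(C)\,d(C)^3=O(s).
\end{equation}

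\begin{proposition}\label{prop:twosite}
We have $\sigma_{ij}(x,y)=\Cov(H_i(x),H_j(y))+O(r^{-4})$.
\end{proposition}

\begin{proof}
We burn in stages, as in~\cite{Pri,JW}. Let $n_z(W)$ be the number of neighbours of $z$ in $W$. Fix the heights off $\{x,y\}$. Call them \emph{admissible} if everything burns when $x$ and $y$ are declared burnt. Let $W$ be the set left unburnt when $x$ and $y$ are both protected from burning. Let $W_y\subset W$ be the set left when we then declare $x$ burnt and continue, still protecting $y$. Define $W_x$ symmetrically.

The configuration with $h_x=i$ and $h_y=j$ is recurrent if and only if the other heights are admissible and one of the conditions
\[
\{i>n_x(W),\ j>n_y(W_y)\},\qquad\{i>n_x(W_x),\ j>n_y(W)\}
\]
holds. Their intersection is $\{i>n_x(W),\ j>n_y(W)\}$.

Admissible heights with prescribed $(W,W_y)$ correspond to triples of recurrent configurations on the graphs induced by $W^c$, $W\setminus W_y$ and $W_y$, with sinks $\partial$, $x$ and $y$. The correspondence subtracts from each height the number of neighbours burnt at later stages. Their number is therefore the number of forests whose three trees span these sets. Hence the number of recurrent configurations with $(h_x,h_y)=(i,j)$ is the sum, over forests $(T_x,T_y,T_\partial)$, of
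\begin{equation}\label{eq:sand}
F_0F_1'+F_1F_0'-F_1F_1',
\end{equation}
where
\begin{align*}
F_0&=\one\{n_x(T_x)<i\},&F_1&=\one\{n_x(T_x\cup T_y)<i\},\\
F_0'&=\one\{n_y(T_y)<j\},&F_1'&=\one\{n_y(T_x\cup T_y)<j\}.
\end{align*}
The same argument for one site, with Lemma~\ref{lem:kernel}, gives $\nu(h_x=i)=\EE H_i(x)$.

Deleting the outgoing edges of $x$ and $y$ from a spanning tree also produces such a forest. Let $S_0$ and $S_1$ be the sets of neighbours of $x$ in $T_x$ and in $T_x\cup T_y$. With $w$ ranging over neighbours of $x$, put
\[
A_0=\sum_{w\in T_\partial}H_i(w,D,S_0),\qquad A_1=\sum_{w\in T_\partial}H_i(w,D,S_1),\qquad A_2=\sum_{w\in T_y}H_i(w,D,S_0),
\]
and define primed quantities symmetrically at $y$. The sum of $H_i(x)H_j(y)$ over the trees producing the forest is
\begin{equation}\label{eq:tree}
A_0A_0'+A_2A_1'+A_1A_2'.
\end{equation}
Attach $y$ to a neighbour and apply Lemma~\ref{lem:kernel}. This gives $A_0+A_2=F_0$ if $y$ has a neighbour in $T_\partial$, and $A_1=F_1$ if $y$ has a neighbour in $T_x$. The symmetric statements hold too.

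We claim that \eqref{eq:sand} and~\eqref{eq:tree} agree on non-exceptional forests. By symmetry there are two cases.

Suppose that $x$ has no neighbour in $T_\partial$. The two expressions are then $F_0F_1'$ and $A_2A_1'$. Both vanish if $y$ has no neighbour in $T_\partial$ or $x$ has none in $T_y$. Otherwise $A_2=F_0$ and $A_1'=F_1'$.

Suppose that $x$ has a neighbour in $T_\partial$ but none in $T_y$. Then $A_2=0$, $A_1=A_0$ and $F_1=F_0$, so the expressions are $F_0F_0'$ and $A_0F_0'$. If $y$ has a neighbour outside $T_y$, then $A_0=F_0$. Otherwise $F_0'=0$.

Both expressions are bounded, so Proposition~\ref{prop:arms}(b) completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $\theta>0$ be a small constant, fixed in Sect.~\ref{sec:defect}. Split~\eqref{eq:expansion} as $H_i=H_i^<+H_i^>$, where $H_i^>$ collects the patterns with $d(C)>\theta r$. The variable $H_i^>(x)$ is bounded and vanishes off $L_x(\theta r)$. By Proposition~\ref{prop:arms}(a) and (b), $\Cov(H_i^>(x),H_j^>(y))=O(r^{-4})$. Therefore
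\begin{equation}\label{eq:split}
\sigma_{ij}=\Cov(H_i(x),H_j^<(y))+\Cov(H_i^<(x),H_j(y))-\Cov(H_i^<(x),H_j^<(y))+O(r^{-4}).
\end{equation}
Sums over patterns are henceforth restricted to $d(C)\le\theta r$. A bar denotes the average over the eight images of a pattern.

For a kernel $g$, let $\Theta g(x)=\sum_{l=1}^2\partial_{a_l}\partial_{b_l}g(a,b)|_{a=b=x}$, with central differences. App.~\ref{app:multi} attaches to each pattern a bilinear form $\langle\cdot,\cdot\rangle_C$ and a number $\beta(C)=O(d(C)^2)$. Put
\[
\mathsf B_i=\sum_Cw_i(C)\,\PP(C)\,\beta(C)=O(\log r).
\]

\medskip
\noindent\textbf{First step: the effect of a pattern at $y$.}
Let $g$ be harmonic in each variable on $B(x,R)^2$. Define $\|g\|$ as the least $\kappa$ with the following two properties:
\begin{itemize}
\item $|g(a,b)-g(x,b)|\le\kappa$ on $B(x,R)^2$;
\item for all zipper edges at distance $\rho\ge R/2$ from $x$, the two oscillations in~\eqref{eq:columns}, with $g$ in place of $G$, are at most $\kappa/\rho$ and $\kappa/\rho^2$.
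\end{itemize}

By~\eqref{eq:cond}, conditioning on a pattern $C$ at $y$ of size $d$ changes $\cG$ by
\[
g_C(a,b)=-\langle\cG(a,\cdot),\cG(\cdot,b)\rangle_C .
\]
Apply Lemma~\ref{lem:average} on $B(y,r/5)$ to the relevant differences of $\cG$. The sum of the squared second derivatives of $\frac1{2\pi}\log|z|$ is $1/(2\pi^2|z|^4)$, so we get
\begin{equation}\label{eq:gC}
\|g_C\|=O(d/r),\qquad\|\bar g_C\|=O(d^2/r^2),\qquad\Theta\bar g_C(x)=-\frac{\beta(C)}{2\pi^2r^4}+O(d^3/r^5).
\end{equation}
Together with~\eqref{eq:moments}, this gives
\begin{equation}\label{eq:sumC}
\sum_Cw_j(C)\,\PP(C)\,\Theta\bar g_C(x)=-\frac{\mathsf B_j}{2\pi^2r^4}+O(r^{-4}).
\end{equation}

\medskip
\noindent\textbf{Second step: two small patterns.}
Let $C'$ be a pattern at $x$ of size $d'$. Then $\PP(C'\mid C)=\det\nabla_{C'}(\cG+g_C)$. Apply Lemma~\ref{lem:det} to $g_C(a,b)-g_C(x,b)$. In its linear term, averaging over the images of $C$ replaces $g_C$ by $\bar g_C$. So the average of $\PP(C'\mid C)/\PP(C')-1$ over the images of both patterns is
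\[
\beta(C')\,\Theta\bar g_C(x)+O\big((d/r)^2(d'/r)^3\big).
\]
By~\eqref{eq:moments} and~\eqref{eq:sumC},
\begin{equation}\label{eq:smallsmall}
\Cov(H_i^<(x),H_j^<(y))=-\frac{\mathsf B_i\mathsf B_j}{2\pi^2r^4}+O\Big(\frac{\log r}{r^4}\Big).
\end{equation}
The same computation shows that the stars at $x$ contribute $O(r^{-4}\log r)$ to $\Cov(H_i(x),H_j^<(y))$.

\medskip
\noindent\textbf{Third step: the asymptotics of the zipper sum.}
In the coordinates used to define the zipper, with $x$ as origin, let $\lambda(\cA)=\Lambda_\cG(a_1,a_2)$. Define
\begin{equation}\label{eq:gamma}
\gamma_i=\frac1{2\pi}\sum_\cA w_i(\cA)\lambda(\cA).
\end{equation}

\begin{lemma}\label{lem:zipper}
For $\|g\|\le c$,
\[
\sum_\cA w_i(\cA)\big(\cI(\cG+g)-\cI(\cG)\big)=\mathcal L_i(g)+O(\|g\|^2r^{-2}),
\]
where $\mathcal L_i$ is linear and $\mathcal L_i(g)=\gamma_i\log r\;\Theta g(x)+O(\|g\|r^{-2})$.
\end{lemma}

\begin{proof}
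Put $\kappa=\|g\|$ and expand each determinant multilinearly in its columns. For a zipper edge at distance $\rho$, the oscillations of the columns over $V_x$ are bounded by constant multiples of the following.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|c|}
\hline
&columns in $X$&column $z$&difference column\\ \hline\hline
$\cG$&$1$&$\rho^{-1}$&$\rho^{-2}$\\ \hline
$g$, for $\rho\le R/2$&$\kappa/r$&$\kappa/r$&$\kappa/r^2$\\ \hline
$g$, for $\rho\ge R/2$&$\kappa/r$&$\kappa/\rho$&$\kappa/\rho^2$\\ \hline
\end{tabular}
\end{center}
Hence the terms with at least two $g$-columns sum to $O(\kappa^2r^{-2})$. The linear terms beyond the initial straight part of the zipper sum to $O(\kappa r^{-2})$.

On the straight part, replace $g$ by its Taylor polynomial of total degree two at $(x,x)$, dropping the terms that depend only on $b$. The remainder changes the three kinds of columns by $O(\kappa/r^3)$, $O(\kappa\rho^2/r^3)$ and $O(\kappa\rho/r^3)$. This costs $O(\kappa r^{-3})$ per edge, and $O(\kappa r^{-2})$ in total.

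The weights $w_i(\cA)$ and the straight parts are equivariant under the symmetries at $x$. We may therefore average the polynomial over these symmetries. Since it is harmonic in $a$, only $\frac12\Theta g(x)\,a\cdot b$ survives.

For the kernel $a\cdot b$, the columns in $X$ contribute $O(1)$ in total. The $k$-th edge has $z=(1,k)$ and $z'=(0,k)$. Up to constants and relative errors $O(1/k)$, the two $\cG$-columns are $a_2/(2\pi k)$ and $-a_1/(2\pi k^2)$. Their perturbations are $a_1+ka_2$ and $-a_1$. This edge therefore contributes
\[
\Lambda_\cG\Big(ka_2,-\frac{a_1}{2\pi k^2}\Big)+\Lambda_\cG\Big(\frac{a_2}{2\pi k},-a_1\Big)+O(k^{-2})=\frac{\lambda(\cA)}{\pi k}+O(k^{-2}).
\]
Sum over $k\le R/2$ and use $\Theta g(x)=O(\kappa r^{-2})$.
\end{proof}

By Proposition~\ref{prop:formula},
\[
\Cov(\one_\cA,\one_C)=\PP(C)\big(\cI(\cG+g_C)-\cI(\cG)\big)+\cD(C).
\]
Sum over $\cA$ and $C$. The defects sum to $O(r^{-4}\log r)$ by Proposition~\ref{prop:defect} below. In the linear term of Lemma~\ref{lem:zipper} we replace $g_C$ by $\bar g_C$. By~\eqref{eq:gC}, both errors in that lemma are then $O(d^2r^{-4})$. Using~\eqref{eq:moments} and~\eqref{eq:sumC}, we obtain
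\begin{equation}\label{eq:allsmall}
\Cov(H_i(x),H_j^<(y))=-\frac{\gamma_i\,\mathsf B_j\log r}{2\pi^2r^4}+O\Big(\frac{\log r}{r^4}\Big).
\end{equation}

\medskip
\noindent\textbf{Fourth step: identification of $\mathsf B_i$.}
Let $G'$ be the Green function of the wired box $B(x,2R)$, extended by zero, and let $\EE'$ be the corresponding expectation. Put $g=G'-\cG$ and use straight zippers. Then $\|g\|\le c$ by~\eqref{eq:columns}. We compute $\EE'H_i(x)-\EE H_i(x)$ in two ways.

Proposition~\ref{prop:formula} and Lemma~\ref{lem:zipper}, with Lemma~\ref{lem:det} for the stars, give $\gamma_i\log r\;\Theta g(x)+O(r^{-2})$. On the other hand, $H_i^>$ contributes $O(r^{-2})$ under both measures, by Proposition~\ref{prop:arms}(a). So Lemma~\ref{lem:det} and~\eqref{eq:moments} give $\mathsf B_i\,\Theta g(x)+O(r^{-2})$.

Now $-4\Theta g(x)$ is the sum, over the two pairs of opposite neighbours of $x$, of the decrease in effective resistance caused by the wiring. The unit current of $\ZZ^2$ between such a pair has energy at least $cr^{-2}$ outside the box. Restricting it to the box and applying Thomson's principle gives $|\Theta g(x)|\ge cr^{-2}$. Therefore
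\[
\mathsf B_i=\gamma_i\log r+O(1).
\]
Each of the three covariances in~\eqref{eq:split} thus equals $-\gamma_i\gamma_j\log^2r/(2\pi^2r^4)+O(r^{-4}\log r)$, by~\eqref{eq:smallsmall} and~\eqref{eq:allsmall}. With the values computed in Sect.~\ref{sec:constants}, this proves Theorem~\ref{thm:main}. \qed

\section{The defect}\label{sec:defect}

\begin{proposition}\label{prop:defect}
If $\theta$ is small enough, then for every arc event at $x$ and all large $N$,
\[
\Big|\sum_{d(C)\le\theta r}w_j(C)\,\cD(C)\Big|\le c\,r^{-4}\log r .
\]
\end{proposition}

\begin{proof}
Fix $(p,q,o)$. Let $G_\Omega$ be the Green function of $\Omega$, and $Z_\Omega$ the determinant of its Laplacian. We make two observations about the forests counted by $n^\pm$. First, the forest and the type of $C$ determine $C$. Second, joining $x$ to $o$, and $\bar v$ to $x$ if $\bar v\in X$, maps them injectively to forests with three trees, as in Proposition~\ref{prop:arms}(c).

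\medskip
\noindent\textbf{First step: paths $Q$ with large winding.}
Start a random walk anywhere. With probability at least $c$, it hits $x$ or closes a loop around $x$ before its argument around $x$ changes by more than a fixed constant. Such a loop meets $Q$. A walk from $p$ that reaches $\{y,y'\}$ inside $\Omega$ turns around $x$ by $2\pi\ell_p(Q)+O(1)$. By the strong Markov property, this has probability $O(e^{-c|\ell_p(Q)|})$.

The number of forests of $\Omega$ with additional roots $y,y'$ is at most $Z_\Omega G_\Omega(y,y)\le cZ_\Omega\log r$. Wilson's algorithm~\cite[Section 4.1]{LP} therefore gives
\[
\sum_C|w_j(C)|\,(n^++n^-)=O\big(Z_\Omega\,e^{-c|\ell_p(Q)|}\log r\big).
\]
Moreover $\sum_QZ_\Omega\le Z$, by the same attachment of $X$ to $o$. So for a large constant $c_0$, the paths with $|\ell_p(Q)|>c_0\log r$ contribute $O(r^{-4})$. It now suffices to prove that
\begin{equation}\label{eq:goal}
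\sum_Q\Big|\sum_Cw_j(C)\,(n^+-n^-)\Big|\le c\,r^{-4}Z .
\end{equation}

Let $t_0$ be a power of two between $r/(80K)$ and $r/(40K)$. Let $t=t(Q)$ be the largest power of two, at most $t_0$, such that $Q$ avoids $B(y,t)$; set $t=0$ if there is none. Fix a large constant $K'$, and choose $\theta$ with $4K'\theta r\le t_0$. Call $C$ \emph{far} from $Q$ if $K'd(C)\le t$, and \emph{near} otherwise.

\medskip
\noindent\textbf{Second step: near patterns.}
Consider near patterns with $k<d(C)\le2k$, where $k\geq1/2$ is dyadic. Then $t<t_0$, so $Q$ meets $B(y,4K'k)$.

If $k\ge1$, the pattern contains a path from a neighbour of $y$ to $y$ that leaves $B(y,k)$. The vertex $y'$ lies in another tree. Hence $\cT(y,k)$ holds in the forest. By Proposition~\ref{prop:arms}(c), the contribution to~\eqref{eq:goal} is at most $ck^{-2}r^{-2}(k/r)^{2+\eta}Z$. The sum over $k$ is $O(r^{-4}Z)$.

\medskip
\noindent\textbf{Third step: far patterns.}
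Put $\eps=d(C)/t$. Apply~\eqref{eq:minors} in $\Omega$ with forced edges $C\setminus e$, and use~\eqref{eq:cond} and the symmetry of $G_\Omega$. This gives
\[
n^+-n^-=Z_\Omega\,M_C\big(G_\Omega(\cdot,p),G_\Omega(\cdot,q)\big).
\]
Here $M_C(f,f')$ is the determinant with rows indexed by $V(C)$ whose columns are $G_\Omega(\cdot,z)-G_\Omega(\cdot,z^+)$ for $z\in C^\circ\setminus\{y\}$, followed by $f$ and $f'$. The rows are in the same order, followed by $y$ and $y'$. We claim that, for $f,f'$ harmonic and bounded by $1$ on $B(y,t/2)$,
\begin{equation}\label{eq:M}
|\bar M_C(f,f')|\le c\,\eps^3\,\PP(C).
\end{equation}

The path $Q$ joins a point within distance $ct$ of $y$ to $\partial$. So $G_\Omega$ differs from the Green function of $B(y,t)$ by $O(1)$ on $B(y,t/2)^2$. Consequently
\[
g(a,b)=(G_\Omega-\cG)(a,b)-(G_\Omega-\cG)(a,y)
\]
is bounded there. It is harmonic in each variable and vanishes for $b=y$. Replacing $G_\Omega$ by $\cG+g$ does not change the columns of $M_C$.

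By Lemma~\ref{lem:det}, if $K'$ is large then $\det\nabla_C(\cG+g)=\PP(C)(1+O(\eps^2))$. The same lemma and Lemma~\ref{lem:charge} let us write $f=(\cG+g)\mu+\mathrm{const}$ on $V(C)$, with $\mu$ supported on $C^\circ$ and $\|\mu\|_1=O(\eps)$. Define $\mu'$ likewise from $f'$.

Now expand the columns of $M_C$ in the basis formed by $(\cG+g)(\cdot,z)$, $z\in C^\circ$, and the constant function. The first columns form an integer basis of the charges on $C^\circ$ of total mass zero. Only the total masses and the constant terms of $f$ and $f'$ therefore matter, and
\[
M_C(f,f')=\pm\det\nabla_C(\cG+g)\cdot\omega_C(f-g\mu,\ f'-g\mu'),
\]
with $\omega_C$ as in App.~\ref{app:multi}. The sign is the same for all images of $C$.

The functions $g\mu$ and $g\mu'$ are harmonic and $O(\eps^2)$ on $B(y,t/2)$. By Lemma~\ref{lem:charge}, $\omega_C(f,f')=O(\eps)$, and removing $g\mu$ and $g\mu'$ costs $O(\eps^3)$. Hence $M_C=\pm\PP(C)(\omega_C(f,f')+O(\eps^3))$, and Lemma~\ref{lem:average} gives~\eqref{eq:M}.

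Expand $G_\Omega(\cdot,p)$ and $G_\Omega(\cdot,q)$ in the Poisson kernels of $B(y,t)$, which are $O(1/t)$ on $B(y,t/2)$. The form $\bar M_C$ is antisymmetric. By~\eqref{eq:M} and~\eqref{eq:moments},
\[
\Big|\sum_{C\text{ far}}w_j(C)(n^+-n^-)\Big|\le\frac c{t^2}\cdot\frac1{t^2}\sum_{a,b}Z_\Omega\,\big|G_\Omega(p,a)G_\Omega(q,b)-G_\Omega(p,b)G_\Omega(q,a)\big|,
\]
where $a,b$ range over the $O(t)$ vertices at distance $t$ from $y$. By~\eqref{eq:minors}, each summand is at most the number of forests of $\Omega$ with additional roots $a,b$ in which $p,q$ lie in the trees of $a,b$ in some order.

Sum over the paths $Q$ with $t(Q)=t$. If $t<t_0$, they all meet $B(y,2t)$. Whether or not $t<t_0$, Proposition~\ref{prop:arms}(c) bounds the result by $ct^{-2}r^{-2}(t/r)^{2+\eta}Z$. Summing over dyadic $t\le t_0$ proves~\eqref{eq:goal}.
\end{proof}

\section{Computing the constants}\label{sec:constants}

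We use the classical values $\mathfrak a(1,0)=\frac14$, $\mathfrak a(1,1)=\frac1\pi$ and $\mathfrak a(2,0)=1-\frac2\pi$. The number $\lambda$ is invariant under rotations and cyclic shifts of $(u,v,w)$. So we may take $x=0$, $u=(1,0)$, $v=(0,1)$ and $w=(-1,0)$. Eliminating the row of $x$ gives, for $X=\{x\}$ and $X=\{x,\bar v\}$ respectively,
\[
\lambda_1=\begin{vmatrix}1/4&1&0\\1/4&0&1\\1/4&-1&0\end{vmatrix}=\frac12,\qquad
\lambda_2=\begin{vmatrix}1/4&0&0&-1\\1/4&1/\pi&1&0\\1/4&1-2/\pi&0&1\\1/4&1/\pi&-1&0\end{vmatrix}=\frac2\pi-\frac12 .
\]
In~\eqref{eq:U} there are $24$ triples for $U_3$ and $8$ for $U_2$. Their contributions to~\eqref{eq:gamma} are
\[
U_3:\ \frac{24\lambda_1}{2\pi}=\frac6\pi,\qquad U_2:\ -\frac{4(\lambda_1-\lambda_2)}{2\pi}=\frac{4-2\pi}{\pi^2},
\]
and $U_1$ contributes nothing. Substituting in~\eqref{eq:H} gives the table in the introduction. Finally $\sum_ii\gamma_i=3/\pi$, which gives the formula for $\Cov_\nu(h_x,h_y)$.

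\appendix

\section{Arm estimates}\label{app:arms}

We use two standard facts~\cite[Chapters 4 and 10]{LP}. Conditioning a uniform spanning tree on some of its edges amounts to contraction and deletion. Identifying vertices stochastically decreases the set of edges in the tree. The determinant argument in the next lemma is Fomin's~\cite{Fom}; see also~\cite{Ken00} for three-branch exponents.

\begin{lemma}\label{lem:three}
Consider a finite connected planar graph that agrees with $\ZZ^2$ on $B(x,2)$, with a root outside this ball. Let $\mathsf e_a$ be the law of the edge by which a walk from $a$ first enters the root. Let $\delta=\max_{a\sim x}\|\mathsf e_a-\mathsf e_x\|_1$, and let $\mathsf g$ be the resistance between $x$ and the root. The probability that three vertices of $V_x$ have branches meeting only at the root is at most $c\delta^2(1+\mathsf g\delta)$.
\end{lemma}

\begin{proof}
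If one of the branches contains $x$, keep only its part after $x$. So some three neighbours of $x$ have disjoint branches avoiding $x$. Delete the outgoing edge of $x$; this map is at most four-to-one. The number of forests with $x$ as a second root is $\mathsf g$ times the number of trees.

For the walk killed at $x$, the entrance law is $(\mathsf e_a-\mathsf e_x)+\vartheta_a\mathsf e_x$. Here $\vartheta_a\le1/\mathsf g$ is the probability of reaching the root before $x$. By planarity, three disjoint branches preserve cyclic order, and cyclic permutations of three objects are even. Fomin's identity thus gives the probability of three disjoint branches with prescribed last edges as the absolute value of a $3\times3$ determinant of entrance laws. Expand in the rows, noting that $\mathsf e_x$ can occur in at most one of them. The sum over the last edges is at most $c(\delta^3+\delta^2/\mathsf g)$.
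\end{proof}

The event $\cT(x,s)$ is decreasing, so its conditional probability given the edges not contained in $B(x,s)$ is at most its probability in the wired ball. There $\delta\le c/s$ and $\mathsf g\le c\log s$. Hence
\begin{equation}\label{eq:three}
\PP\big(\cT(x,s)\,\big|\,\text{edges not contained in }B(x,s)\big)\le cs^{-2}.
\end{equation}

\begin{lemma}\label{lem:four}
Let $\rho\le r/10$, and let $p,q,o$ be distinct neighbours of $x$. Let $\mathcal F$ be the event that no two of $p,q,o,\partial$ are joined by a tree path avoiding $B(y,\rho)$. For some $\eta>0$ and all large $N$, we have $\PP(\mathcal F)\le cr^{-2}(\rho/r)^{2+\eta}$.
\end{lemma}

\begin{proof}
The event is decreasing, so we may contract $B(y,\rho)$ and take it as the root. The four branches must then be disjoint.

Fix a set $E$ of entrance edges. As $N\to\infty$, the function $\mathsf e_a(E)$ converges to a harmonic function outside $B(y,\rho)$ with values in $[0,1]$. Multiply it by a smooth cutoff vanishing on $B(y,2\rho)$ and equal to $1$ off $B(y,3\rho)$. The Laplacian of the product has $\ell^1$ norm $O(1)$ by the difference estimates. It has total mass zero, because the product is bounded. The product is a constant plus the $\cG$-potential of these charges, so its gradient at $x$ is $O(\rho/r^2)$.

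Thus $\delta\le c\rho/r^2$, while $\mathsf g\le c\log r$. By Lemma~\ref{lem:three}, the branches of $p,q,o$ are disjoint with probability at most $c\rho^2r^{-4}$.

In Wilson's algorithm, a walk from $\partial$ must next reach $B(y,\rho)$ without hitting the branch of $p$. In each dyadic annulus around $y$ between radii $\rho$ and $r/2$, it closes a loop, and hence hits that branch, with probability at least $c$. This gives the factor $(\rho/r)^\eta$.
\end{proof}

To pass from forests to trees, fix a set of \emph{marks} that includes $\partial$, and consider forests in which every tree contains a mark. The \emph{skeleton} $\Sigma$ of such a forest is the union of the marks and the paths between them. The number of forests with skeleton $\Sigma$ is $\det\Delta_\Sigma$, where $\Delta_\Sigma$ has Dirichlet conditions on $\Sigma$. A \emph{bridge} is a self-avoiding path that joins two components of $\Sigma$ and is otherwise disjoint from it.

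\begin{lemma}\label{lem:bridge}
There is a constant $K$ with the following property. Let $\mathcal S$ be a family of skeletons. Assign to each $\Sigma\in\mathcal S$ an annulus $B(z,Ks)\setminus B(z,s)$ in the box that is crossed by two of its components. Let $\mathcal S'$ consist of all $\Sigma\cup\mathsf b$, with $\mathsf b$ a bridge in the assigned annulus. The number of forests with skeleton in $\mathcal S$ is at most $c$ times the number with skeleton in $\mathcal S'$, where $c$ depends only on the number of marks.
\end{lemma}

\begin{proof}
The skeleton $\Sigma$ is determined by $\Sigma\cup\mathsf b$ and by the partition of the marks that $\Sigma$ induces. So it is enough to prove $\sum_{\mathsf b}\det\Delta_{\Sigma\cup\mathsf b}/\det\Delta_\Sigma\ge1$.

Give a walk the weight $4^{-(\text{number of steps}-1)}$. The summand is the total weight of the walks with interior off $\Sigma$ whose loop erasure is $\mathsf b$~\cite[Chapter 9]{LL}. Let $\Sigma_1$ be one crossing component and $\Sigma_2=\Sigma\setminus\Sigma_1$. The sum is at least the total weight $J$ of such walks from $\Sigma_1$ to $\Sigma_2$ that stay in the annulus.

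Choose $0\le\phi\le1$ supported in the annulus and equal to $1$ between radii $2s$ and $Ks/2$, with Dirichlet energy $\cE(\phi)$ bounded independently of $K$ and $s$. Let $f^\pm$ equal $\phi$ on $\Sigma_1$, $\pm\phi$ on $\Sigma_2$ and $0$ off the annulus, and be harmonic elsewhere. Expanding the energies gives $\cE(f^-)-\cE(f^+)\le4J$. By the Dirichlet principle, $\cE(f^+)\le\cE(\phi)$.

For $2s\le n\le Ks/2$, the function $f^-$ takes both values $\pm1$ on the boundary of $B(z,n)$. This cycle has $8n$ edges, so it carries energy at least $1/(2n)$. Hence $\cE(f^-)\ge\frac12\log K-c$, and $J\ge1$ for large $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:arms}]
(a) Mark $V_x$ and $\partial$. Let $u$ be the neighbour whose branch leaves $B(x,s)$ and returns, and delete the edge $x\to w$. Both components of the skeleton cross $B(x,s)\setminus B(x,s/K)$. After adding a bridge there, we have a tree in which no two of $u,x,w$ are joined inside $B(x,s/K)$. Apply Lemma~\ref{lem:bridge} and~\eqref{eq:three}.

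(b) Mark $V_x$, $V_y$ and $\partial$. For a tree in $L_x(s)\cap L_y(s)$, delete the outgoing edges of $x$ and $y$, and choose triples $(u,x,w)$ as in (a) at both sites. For an exceptional forest, take $s=r/10$, and choose at each site a triple with one vertex in each tree.

In both cases, the vertices of the triple at $z\in\{x,y\}$ are not joined to each other inside $B(z,s)$. Each is joined by the skeleton to the outside of that ball. Moreover, identifying the vertices of each triple would make the forest connected. So as long as the skeleton is disconnected, two of its components cross one of the annuli $B(z,s)\setminus B(z,s/K)$. Two applications of Lemma~\ref{lem:bridge} yield trees in $\cT(x,s/K)\cap\cT(y,s/K)$. Apply~\eqref{eq:three} twice.

(c) Mark $p,q,o,a,b,\partial$ and $V_y$. All three components cross $B(x,r/10)\setminus B(x,r/(10K))$. Two bridges there and~\eqref{eq:three} give the first bound.

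If the path from $o$ to $\partial$ meets $B(y,\rho)$, add the two bridges in $B(y,K\rho)\setminus B(y,\rho)$ instead. The resulting tree lies in the event $\mathcal F$ of Lemma~\ref{lem:four}, for radius $K\rho$. The bridges also preserve $\cT(y,k)$. Since $\mathcal F$ depends only on edges outside $B(y,k)$, the last assertion follows from~\eqref{eq:three}.
\end{proof}

\section{Expansions around a pattern}\label{app:multi}

Let $C$ be a pattern at $y$ of size $d$. All bounds below are uniform in the shape of $C$.

\begin{lemma}\label{lem:charge}
Every $f$ harmonic on $B(y,2d)$ can be written uniquely on $V(C)$ as $\cG\mu[f]+f^C$, with $\mu[f]$ supported on $C^\circ$ and $f^C$ constant. Let $m[f]$ be the total mass of $\mu[f]$, and put $\omega_C(f,f')=m[f]\,f'^{\,C}-m[f']\,f^C$. With suprema and oscillations over $B(y,2d)$,
\[
\|\mu[f]\|_1\le c\osc f,\qquad|\omega_C(f,f')|\le c\big(\osc f\,\sup|f'|+\osc f'\,\sup|f|\big).
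\]
\end{lemma}

\begin{proof}
Let $\Phi\ge0$ vanish on $C^\circ$, be harmonic elsewhere, and differ from $\mathfrak a$ by a bounded function. Then $\|\Delta\Phi\|_1=1$ and $\Phi(y')>0$. Comparison with the same function for $B(y,d)$ gives $\Phi\ge c$ at distance $2d$ from $y$. Let $\hat f$ be the bounded harmonic extension of $f|_{C^\circ}$ to $\ZZ^2$. By the maximum principle,
\begin{equation}\label{eq:maxp}
|f-\hat f|\le c\,(\osc f)\,\Phi\quad\text{on }B(y,2d).
\end{equation}

Suppose that a representation exists. A bounded function that is harmonic off $C^\circ$ is determined by its values on $C^\circ$, so
\[
\cG\mu[f]+f^C=\hat f-m[f]\,\Phi\quad\text{on }\ZZ^2 .
\]
Evaluating at $y'$ and using~\eqref{eq:maxp} gives $|m[f]|\le c\osc f$. On $C^\circ$ we have $\mu[f]=\Delta(\hat f-f)-m[f]\Delta\Phi$, which is at most $c\,(\osc f)|\Delta\Phi|$ in absolute value, again by~\eqref{eq:maxp}. This proves the first bound. Taking $f=0$ gives uniqueness, and existence follows by counting dimensions.

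Letting the argument tend to infinity shows that $f^C-\hat f(\infty)$ is a multiple of $m[f]$, with a coefficient depending only on $C$. So $\omega_C(f,f')=m[f]\hat f'(\infty)-m[f']\hat f(\infty)$, which gives the second bound.
\end{proof}

Note that $\mu[f]=(\nabla_C\cG)^{-1}\nabla_Cf$. Define $\langle\phi,f\rangle_C=\sum_{z\in C^\circ}\phi(z)\mu[f](z)$.

\begin{lemma}\label{lem:average}
Let $t\ge8d$ and $\eps=d/t$. Let $\phi,f,f'$ be harmonic and bounded by $1$ on $B(y,t)$. Then $\langle\phi,f\rangle_C=O(\eps)$. There is a number $\beta(C)=O(d^2)$, depending only on the orbit of $C$, such that
\[
\overline{\langle\phi,f\rangle}_C=\beta(C)\,\nabla\phi(y)\cdot\nabla f(y)+O(\eps^3),\qquad\bar\omega_C(f,f')=O(\eps^3).
\]
\end{lemma}

\begin{proof}
By the difference estimates, each function is, on $B(y,2d)$, a sum of homogeneous discrete harmonic polynomials of degrees $l=0,1,2$ and sizes $O(\eps^l)$, plus a harmonic remainder of size $O(\eps^3)$. Lemma~\ref{lem:charge} gives the first assertion, and shows that only pairs of total degree at most two matter for the others.

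Constants carry no charge. The harmonic polynomials of degree one and two contain no nonzero element invariant under the symmetries at $y$. So only the pair of degrees $(1,1)$ survives the average. An invariant bilinear form on linear functions is a multiple of the scalar product. This defines $\beta(C)$, and Lemma~\ref{lem:charge} bounds it. For the antisymmetric form $\bar\omega_C$ the multiple is zero.
\end{proof}

\begin{lemma}\label{lem:det}
Let $t\ge16d$ and $\eps=d/t$. Let $g$ be harmonic in each variable and bounded by $\kappa\le c$ on $B(y,t)^2$. Put $\mathsf K=(\nabla_C\cG)^{-1}\nabla_Cg$. Then
\[
\frac{\det\nabla_C(\cG+g)}{\PP(C)}=1+\operatorname{tr}\mathsf K+O(\kappa^2\eps^3),\qquad\overline{\operatorname{tr}\mathsf K}=\beta(C)\,\Theta g(y)+O(\kappa\eps^3).
\]
If $g(\cdot,y)=0$, then both $\operatorname{tr}\mathsf K$ and the operator norm of $\mathsf K$ on $\ell^1$ are $O(\kappa\eps^2)$.
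\end{lemma}

\begin{proof}
The left-hand side is $\det(I+\mathsf K)$. Write $g(a,b)=\sum_s\mathsf p_s(a)g(s,b)$, where $\mathsf p_s$ are the Poisson kernels of $B(y,t)$. By Harnack's inequality, $\sum_s\sup_{B(y,t/2)}\mathsf p_s\le c$. Since $\operatorname{tr}\mathsf K=\sum_s\langle g(s,\cdot),\mathsf p_s\rangle_C$, Lemma~\ref{lem:average} gives its average. Next,
\[
\mathsf K=\mu[g(\cdot,y)]\otimes1+\sum_s\mu[\mathsf p_s]\otimes\big(g(s,\cdot)-g(s,y)\big).
\]
Define the size of $\mu\otimes\phi$ as $\|\mu\|_1\sup_{C^\circ}|\phi|$. The first term has size $O(\kappa\eps)$, and the others have total size $O(\kappa\eps^2)$. This proves the last assertion.

Expand $\det(I+\mathsf K)$ as a sum, over sets of these rank one terms, of the determinants of their pairings. By Hadamard's inequality, a set of $n$ terms contributes at most $n^{n/2}$ times the product of their sizes. The first term occurs at most once in each set. Hence the sets with $n\ge2$ contribute $O(\kappa^2\eps^3)$ in total.
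\end{proof}

\end{document}
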